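\documentclass[paper=A4]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\td}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\Loop}{\mathcal{L}}
\newcommand{\IUV}{\mathcal{I}}
\newcommand{\JIR}{\mathcal{J}}
\newcommand{\Sec}{\mathcal{S}}
\newcommand{\Dom}{\mathcal{D}}
\DeclareMathOperator{\Sym}{Sym}
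\DeclareMathOperator{\RePart}{Re}
\DeclareMathOperator{\ImPart}{Im}

\title{Renormalons in four-dimensional $\phi^4$ theory with many components}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the renormalized perturbation series of the massive $O(N)$ model in four dimensions is not Borel summable, for every sufficiently large $N$. The sum over all Feynman graphs has a singularity on the positive Borel axis. For the four-point function, its position tends with $N$ to the value predicted for the first ultraviolet renormalon. We also show that in any given disc, the Borel transforms of all Green's functions are holomorphic away from the positive axis once $N$ is large.
\end{abstract}

\tableofcontents

\section{Introduction}

The $O(N)$ model in four Euclidean dimensions has the propagator $\delta_{ab}/(p^2+m^2)$, with $m>0$, and the interaction
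\begin{equation}\label{eq:interaction}
  \frac{4\pi^2 g}{N+8}\,(\phi\cdot\phi)^2 .
\end{equation}
In this normalization, the coupling runs with the scale $\Lambda$ according to $\td g/\td\log\Lambda^2=g^2+O(g^3)$. Renormalization at zero momentum (the BPHZ scheme) turns each Green's function into a formal power series $f=\sum_n f_ng^n$ with finite coefficients. Such a series is \emph{Borel summable} if its \emph{Borel transform}
\begin{equation}\label{eq:borel}
  \hat f(t)=\sum_{n\geq1}f_n\frac{t^{n-1}}{(n-1)!}
\end{equation}
converges near zero and continues analytically along the positive axis, with at most exponential growth. The Laplace integral of $\hat f$ then assigns a value to $f$. This works for $\phi^4$ theory in two and three dimensions \cite{EMS,MS}.

In four dimensions it has been expected to fail since the 1970s \cite{GrossNeveu,Lautrup,tHooft,Parisi}. A chain of $n$ renormalized bubbles grows like $\log^n q^2$. Inserted into a convergent loop, it produces an integral like
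\begin{equation*}
  \int_1^\infty\frac{\log^n x}{x^2}\,\td x=n!,
\end{equation*}
and the sum of these graphs has a singularity at $t=1$, called the first \emph{ultraviolet renormalon} \cite{BergereDavid,Beneke}.

For the sum over \emph{all} graphs, the rigorous results are upper bounds. Using Hepp's sectors \cite{Hepp}, de Calan and Rivasseau \cite{CR} proved that \eqref{eq:borel} has a positive radius of convergence, and Kopper \cite{Kopper} obtained such bounds from flow equations. Building on \cite{MNRS}, David, Feldman and Rivasseau \cite{DFR} showed that the radius is at least $1$. A bound in the other direction is harder, because renormalized amplitudes have both signs and the chains are very few among factorially many graphs. It has even been argued that the renormalons of $\phi^4$ theory probably cancel \cite{Suslov}.

One way to look at the full sum is to simplify the integrals. Panzer \cite{Panzer} replaced them by their rational \emph{Hepp bounds} and proposed to renormalize those. In the resulting tropical field theory, a recursion sums all graphs \cite{Borinsky}, and Balduf and Panzer \cite{BP} computed hundreds of orders. In a kinematic scheme, their data shows singularities on the positive axis. This is numerical evidence in a model. Here we prove the existence of such a singularity for the actual Feynman integrals, when the field has many components.

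\paragraph{Renormalons}
Let $S_2(p)$ denote the connected two-point function, without the free term. Let $S_4(p)$ denote the connected four-point function with indices $(1,1,2,2)$ and momenta $(p,-p,0,0)$. In both cases we remove the free external propagators.

\begin{theorem}\label{thm:main}
  Fix $m>0$, a momentum $p\neq0$ and $0<\eta<1$. There is an $N_0$ such that, for every $N\geq N_0$, the Borel transform of $S_4(p)$ has a radius of convergence
  \begin{equation*}
    1\leq t_N<1+\eta,
  \end{equation*}
  and the positive number $t_N$ is its only singular point on the circle $\abs{t}=t_N$. The same holds for $S_2(p)$, with $1\leq t_N<2+\eta$.
\end{theorem}

\begin{corollary}\label{cor:main}
  For all sufficiently large $N$, the renormalized perturbation series of $S_2(p)$ and $S_4(p)$ diverge factorially and are not Borel summable.
\end{corollary}

These are statements about each fixed $N\geq N_0$, with all orders in $1/N$ included. The expectation that many components should prevent cancellations is old, see \cite[Chapter~II.6]{Rivasseau} for background, but we know of no earlier proof. We do not reach small values like $N=1$, and we do not show that $t_N$ is exactly $1$.

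\paragraph{The Borel plane}
To find the singularity, we continue the Borel transform far beyond the disc of \cite{DFR}.

\begin{theorem}\label{thm:slit}
  Fix $m,P,T>0$. There is an $N_0$ such that, for every $N\geq N_0$, the Borel transforms of all connected Green's functions at momenta $\abs{p_i}\leq P$ are holomorphic in the slit disc
  \begin{equation*}
    \{t\in\C\colon\abs{t}<T\}\setminus[1,\infty).
  \end{equation*}
\end{theorem}

This agrees with the prediction that the only other singularities come from instantons \cite{Lipatov}, beginning at $t=-(N+8)/6$.

\paragraph{Persistence of singularities}
The proof of Theorem~\ref{thm:slit} uses Polchinski's flow equation \cite{Polchinski,KKS}. As in \cite{DFR}, we expand in the running coupling. We then let the logarithm of the scale become complex, which avoids the Landau pole, and estimate the flow in weighted convolution algebras of the kind used for differential equations \cite{Costin}.

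The outcome is a bound $\exp(C\abs{\ImPart t}^{-8})$ that is uniform in $N$. It blows up at the real axis, but slowly enough for Levinson's theorem on normal families. If the singularity were absent for infinitely many $N$, it would therefore also be absent from the first correction in $1/N$. That correction consists of chains of bubbles, and it is singular. So we never need to compute the strength of the renormalon at finite $N$.

\subsection*{Outline of the paper}
Section~\ref{sec:flow} sets up the flow equation and an iteration that converges to the renormalized series. In Section~\ref{sec:borel} we bound the iterates and prove Theorem~\ref{thm:slit}. Section~\ref{sec:renormalons} computes the first order in $1/N$ and deduces Theorem~\ref{thm:main}.

\section{Flow equations and basic properties}\label{sec:flow}

We choose the unit of mass so large that $m^2\leq1/8$ and all external momenta of interest have norm at most $1/2$. Throughout, we set
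\begin{equation*}
  \eps=\frac1{N+8}.
\end{equation*}

\subsection{Index lines}

Draw each vertex \eqref{eq:interaction} as a dashed line that joins two \emph{index lines}, one for each factor $\phi\cdot\phi$. In a graph, every closed index line contributes a factor $N$, and the open index lines pair up the external legs. Let $L_k(p_1,\ldots,p_{2k})$ denote the sum of all connected amputated graphs that pair leg $2i-1$ with leg $2i$, for every $i$. We fix the sign such that a single vertex contributes $32\pi^2\eps g$ to $L_2$.

A connected Green's function is a sum over pairings of these kernels, times Kronecker symbols. In particular, up to sign,
\begin{equation*}
  S_2(p)=L_1(p,-p)\quad\text{and}\quad S_4(p)=L_2(p,-p,0,0).
\end{equation*}
The kernel $L_k$ is invariant under $O(4)$ and under the $2^kk!$ permutations that preserve the pairing. We write $\Sym$ for the average over these permutations.

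If we contract each index line to a point, the dashed lines form a connected graph, say with $\ell$ loops. Since $N\eps=1-8\eps$, the original graph enters $L_k/\eps^{k-1}$ with the factor
\begin{equation}\label{eq:counting}
  \eps^{\ell}\,(1-8\eps)^{\#\{\text{closed index lines}\}}.
\end{equation}
Each order in $g$ is thus a polynomial in $\eps$, and we may let $\eps$ be any complex number with $\abs{\eps}\leq1$.

\subsection{The flow}

Fix a smooth function $0\leq\chi\leq1$ which equals $1$ on $(-\infty,\frac14]$ and $0$ on $[1,\infty)$. We regularize the propagator by the factor $\chi(e^{-\tau_0}p^2)$, where $\tau_0>0$ is the logarithm of the squared cutoff. The bare interaction consists of \eqref{eq:interaction} with a bare coupling, together with counterterms $\phi\cdot\phi$ and $\partial\phi\cdot\partial\phi$.

Let $\rho(\tau)=\min\{1,1+\tau\}$. For $-1\leq\tau\leq\tau_0$, we write $L_k(\tau,\cdot)$ for the kernels computed with the propagator
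\begin{equation*}
  \frac{\chi(e^{-\tau_0}p^2)-\rho(\tau)\chi(e^{-\tau}p^2)}{p^2+m^2}.
\end{equation*}
They equal the bare interaction at $\tau=\tau_0$ and the regularized Green's functions at $\tau=-1$. We pass to the dimensionless kernels
\begin{equation*}
  Q_k(\tau,p)=\frac{e^{(k-2)\tau}L_k(\tau,e^{\tau/2}p)}{(k-1)!\,(32\pi^2\eps)^{k-1}}.
\end{equation*}
In these variables, the negative derivative of the propagator with respect to $\tau$ is
\begin{equation}\label{eq:Gdot}
  \dot G(\tau,q)=\frac{\rho'(\tau)\chi(q^2)-\rho(\tau)q^2\chi'(q^2)}{q^2+m^2e^{-\tau}}.
\end{equation}
It vanishes for $\abs{q}\geq1$. For $\tau>0$ it also vanishes for $\abs{q}\leq1/2$, and it extends holomorphically to $\RePart\tau>0$, with bounded derivatives of each order in $q$. The jump of $\rho'$ at $\tau=0$ plays no role, because we only use integrals over $\tau$.

The derivative of a graph with respect to $\tau$ marks one edge, and removing this edge leaves either one connected graph or two. This is Polchinski's equation \cite{Polchinski}. For the generating functional $L=\sum_k\frac{1}{2^kk!}\int L_k\prod_i\phi(p_{2i-1})\cdot\phi(p_{2i})$ it reads $\partial_\tau L=-\frac12\langle\delta,\dot G\delta\rangle L+\frac12\langle\delta L,\dot G\,\delta L\rangle$ before rescaling. In terms of the kernels, it is
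\begin{equation}\label{eq:flow}
  \partial_\tau Q_k=\big(k-2+\tfrac12p\cdot\partial_p\big)Q_k-\Loop_kQ_{k+1}+k\sum_{i+j=k+1}Q_i\circ Q_j .
\end{equation}
The removed edge either closes an index line or joins two of them, so
\begin{align*}
  \Loop_kF=k\int\frac{\td^4q}{\pi^2}\,\dot G(\tau,q)\big[&(1-8\eps)F(p_1,\ldots,p_{2k},q,-q)\\
  &+2k\eps\Sym F(p_1,\ldots,p_{2k-1},q,-q,p_{2k})\big].
\end{align*}
The product of kernels with $2i$ and $2j$ legs is
\begin{equation*}
  F\circ F'=\Sym\big[F(p_1,\ldots,p_{2i-1},q)\,\dot G(\tau,q)\,F'(-q,p_{2i},\ldots,p_{2k})\big],
\end{equation*}
where $q=-p_1-\cdots-p_{2i-1}$.

\begin{remark}
  If the kernels are independent of the momenta and $\dot G$ is replaced by a constant, then \eqref{eq:flow} becomes a local potential approximation. The recursion that sums the Hepp bounds is an equation of this type \cite{Borinsky,Benedetti}. We keep the full dependence on the momenta.
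\end{remark}

\subsection{Renormalization}

As in \cite{Polchinski}, the support of $\dot G$ allows us to restrict \eqref{eq:flow} to the convex sets
\begin{equation*}
  M_k=\Big\{p\in(\R^4)^{2k}\colon\sum_ip_i=0\ \text{and all}\ \abs{p_i}\leq1\Big\}.
\end{equation*}
Fix an integer $J\geq2$, to be chosen in Section~\ref{sec:borel}. For functions on $M_k$ with the symmetries of $L_k$, we use the submultiplicative norm
\begin{equation*}
  \abs{F}=\sum_{j=0}^{2J+2}\frac1{j!}\sup_{p\in M_k}\abs{D^jF(p)},
\end{equation*}
where $\abs{D^jF(p)}$ is the operator norm with respect to the norm $\sum_i\abs{v_i}$ on tangent vectors. The letter $C$ denotes constants that may depend on $m$, $\chi$ and $J$, but not on $k$, $\tau$ or $\eps$.

The linear maps from $p$ to the arguments of the three factors in $F\circ F'$ have norm at most one, because $\sum_iv_i=0$. The product extends by zero across $\abs{q}=1$, where $\dot G$ vanishes to infinite order. Hence
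\begin{equation}\label{eq:basic}
  \abs{F\circ F'}\leq C\abs{F}\,\abs{F'}
  \quad\text{and}\quad
  \abs{\Loop_kF}\leq Ck(1+k\abs{\eps})\abs{F}
\end{equation}
for $\tau\in[-1,0]$ and for $\RePart\tau>0$.

The first term on the right of \eqref{eq:flow} gives rise to the dilations
\begin{equation*}
  (U_\sigma F)(p)=e^{-(k-2)\sigma}F(e^{-\sigma/2}p),\qquad\sigma\geq0.
\end{equation*}
For $n\geq-1$, let $\Pi_nF$ be the homogeneous term of degree $2(n-k+2)$ in the Taylor expansion of $F$ at zero, with $\Pi_nF=0$ if this degree is negative. Then $U_\sigma\Pi_nF=e^{-n\sigma}\Pi_nF$. There are no terms of odd degree, since $F$ is even. So for $\Pi_{\geq n}=1-\sum_{j<n}\Pi_j$, Taylor's theorem gives
\begin{equation}\label{eq:taylor}
  \abs{U_\sigma\Pi_{\geq n}F}\leq Ce^{-\max\{n,k-2\}\sigma}\abs{F}
  \qquad\text{for $1\leq n\leq J$.}
\end{equation}
The constant is uniform in $k$, because nothing is subtracted when $k\geq n+2$.

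The terms $\Pi_{-1}Q_1$, $\Pi_0Q_1$ and $\Pi_0Q_2$ correspond to the mass, the field strength and the coupling. The BPHZ scheme fixes the three bare parameters by
\begin{equation}\label{eq:conditions}
  \Pi_{-1}Q_1=\Pi_0Q_1=0\quad\text{and}\quad\Pi_0Q_2=g\qquad\text{at $\tau=-1$.}
\end{equation}
We integrate these three terms upwards in $\tau$ and all others downwards, using
\begin{align*}
  (\JIR S)(\tau)&=\int_{-1}^\tau\big(e^{\tau'-\tau}\Pi_{-1}+\Pi_0\big)S(\tau')\,\td\tau',\\
  (\IUV S)(\tau)&=-\int_0^\infty U_\sigma\Pi_{\geq1}S(\tau+\sigma)\,\td\sigma .
\end{align*}
The following is the renormalization theorem in the form of \cite{Polchinski,KKS}.

\begin{proposition}\label{prop:renormalization}
  Each coefficient of the series $Q_k$ in $g$ converges as $\tau_0\to\infty$. The limit solves \eqref{eq:flow} and \eqref{eq:conditions}, and the norm of each coefficient is bounded by a polynomial in $\tau$.
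\end{proposition}
\begin{proof}
  At $\tau=\tau_0$ we have $\Pi_{\geq1}Q_k=0$. Variation of constants thus gives
  \begin{equation*}
    Q_k=g\delta_{k2}+(\IUV+\JIR)\Big(-\Loop_kQ_{k+1}+k\sum_{i+j=k+1}Q_i\circ Q_j\Big),
  \end{equation*}
  where the bracket is set to zero for $\tau>\tau_0$. The coefficient of $g^n$ in $Q_k$ vanishes for $k>n+1$. On the right, it only involves lower orders and the same order of $Q_{k+1}$. Induct upwards on $n$ and downwards on $k$. By \eqref{eq:basic} and \eqref{eq:taylor} we get polynomial bounds that are uniform in $\tau_0$, and the limit follows by dominated convergence.
\end{proof}

From now on, $Q_k$ denotes this limit. The series $Q_k(-1,\cdot)$ are the renormalized Green's functions, up to normalization.

\subsection{The running coupling}

We call $h(\tau)=Q_2(\tau,0)$ the \emph{running coupling} and write
\begin{equation*}
  Q_k=h^{k-1}V_k .
\end{equation*}
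The $V_k$ are power series in $g$ with $V_2(\tau,0)=1$ and $V_1=O(g)$. At zero momentum, the equation \eqref{eq:flow} for $k=2$ says that $h'=\alpha h+\beta h^2$, where
\begin{equation}\label{eq:alphabeta}
  \alpha=4\dot G(\tau,0)V_1(\tau,0)\quad\text{and}\quad\beta=-(\Loop_2V_3)(\tau,0).
\end{equation}
Note that $\alpha=0$ for $\tau>0$. The solution with $h(-1)=g$ is
\begin{equation}\label{eq:h}
  h(\tau)=\frac{g\,u(\tau)}{1-g\int_{-1}^\tau u\beta}
  \qquad\text{with}\qquad u(\tau)=\exp\int_{-1}^\tau\alpha .
\end{equation}
The flow becomes $\partial_\tau V_k=(k-2+\frac12p\cdot\partial_p)V_k+A_k+B_k$, with the sources
\begin{equation}\label{eq:sources}
  \begin{aligned}
  A_k&=k\sum_{i+j=k+1}V_i\circ V_j-(k-1)\alpha V_k,\\
  B_k&=-h\Loop_kV_{k+1}-(k-1)\beta hV_k .
  \end{aligned}
\end{equation}
Two features of these sources will be important. For $\tau>0$, the function $A_k$ vanishes near $p=0$. And every term of $B_k$ has a factor $h$.

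\begin{example}\label{ex:oneloop}
  At order $g^0$ we have $V_1=0$, $V_2=1$ and
  \begin{equation*}
    V_3^{\mathrm{tree}}=\IUV(3\cdot 1\circ1)=-3\Sym G(\tau,p_1+p_2+p_3),
    \qquad G(\tau,q)=\frac{1-\rho(\tau)\chi(q^2)}{q^2+m^2e^{-\tau}}.
  \end{equation*}
  Let $b=-(\Loop_2V_3^{\mathrm{tree}})(\tau,0)$ be the corresponding value of $\beta$. It is bounded on $[-1,0]$. For $\RePart\tau>0$ we have $G(\tau,0)=0$. So $V_3^{\mathrm{tree}}$ equals $-G(\tau,q)$ at $(0,0,0,0,q,-q)$ and $-2G(\tau,q)$ at $(0,0,0,q,-q,0)$. The dependence on $\eps$ cancels, and with $x=q^2$ we find
  \begin{equation}\label{eq:b}
    b(\tau)=-2\int_0^\infty\frac{x^2\chi'(x)(1-\chi(x))}{(x+m^2e^{-\tau})^2}\,\td x=1+O(e^{-\RePart\tau}).
  \end{equation}
\end{example}

We will approximate the solution by an iteration in which the order of the steps matters.

\begin{definition}\label{def:iteration}
  Given a pair $(V,\beta)$, compute $\alpha$ from \eqref{eq:alphabeta}, then $h$ from \eqref{eq:h}, and the sources from \eqref{eq:sources}. The \emph{next iterate} $(V^*,\beta^*)$ is
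  \begin{align*}
    V_k^*&=\delta_{k2}+\IUV(A_k+B_k)\qquad\text{for $k\geq2$},\\
    \beta^*&=-(\Loop_2V_3^*)(\tau,0),\\
    V_1^*&=(\IUV+\JIR)\big(V_1\circ V_1-h\Loop_1V_2^*\big).
  \end{align*}
  We start from $V_k=\delta_{k2}$ and $\beta=b$.
\end{definition}

\begin{lemma}\label{lem:iteration}
  Each coefficient of the iterates agrees, after finitely many steps, with the corresponding coefficient of the renormalized solution.
\end{lemma}
\begin{proof}
  The renormalized solution is a fixed point. Indeed, its coefficients grow only polynomially, so the boundary term $U_\sigma\Pi_{\geq1}V_k(\tau+\sigma)$ tends to zero as $\sigma\to\infty$.

  All iterates have $V_1=O(g)$ and $h=O(g)$. The coefficient of $g^n$ in $V_k^*$ therefore depends only on finitely many coefficients of lower order, and on the coefficients of $g^n$ in the $V_i$ with $i<k$. The coefficient of $g^n$ in $\beta^*$ is determined by that in $V_3^*$. Induct on $n$, and then on $k$.
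\end{proof}

Definition~\ref{def:iteration} also makes sense for $\RePart\tau>0$. In this case, integrals from $-1$ to $\tau$ are taken along the path
\begin{equation*}
  \gamma_\tau=[-1,0]\cup[0,\tau].
\end{equation*}
For $\tau\in[-1,0]$ we set $\gamma_\tau=[-1,\tau]$. By induction, each coefficient of each iterate is holomorphic for $\RePart\tau>0$. In every closed subsector of this half-plane, it is continuous up to $\tau=0$ and polynomially bounded.

\section{The Borel plane}\label{sec:borel}

We now fix a radius $T\geq1$ and set $J=\lceil2T\rceil+1$. For an angle $\abs{\vartheta}<\pi/2$ and a number $0<d<\cos\vartheta$, consider the convex domain
\begin{equation*}
  \Omega=\big\{t\in\C\colon\abs{t}<T\ \text{and}\ \RePart\big((1-t)e^{i\vartheta}\big)>d\big\}.
\end{equation*}
It contains the origin and keeps a distance of at least $d$ from $t=1$. These domains cover the slit disc of Theorem~\ref{thm:slit}. To study $\Omega$, we let $\tau$ range over
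\begin{equation*}
  \Dom=[-1,0]\cup\Sec,\qquad\text{where}\qquad\Sec=\{\sigma+\sigma'e^{i\vartheta}\colon\sigma,\sigma'\geq0\}.
\end{equation*}
At the point $\tau=0$ of $\Sec$, all functions are understood as limits from within $\Sec$.

The crucial point is that we need one range of $\eps$ for all $\vartheta$ and $d$. Constants $C$ may depend on $T$, but never on $\vartheta$, on $d$, or on the parameter $K$ below.

\subsection{Convolution norms}

Let $K\geq1$ and $\delta=d/(2T)$. Write $\tau_+=\tau$ for $\tau\in\Sec$ and $\tau_+=0$ for $\tau\in[-1,0]$.

\begin{definition}
  For $\tau\in\Dom$ and $k\geq1$, define the weight
  \begin{equation*}
    w_{\tau,k}(t)=\exp\big(-(K+k+\delta\abs{\tau_+})\abs{t}-\max\{0,\RePart(\tau_+t)\}\big).
  \end{equation*}
  Let $f$ be a series in $g$ whose coefficients are numbers or kernels. If $\hat f$ extends holomorphically to $\Omega$, we set
  \begin{equation*}
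    \norm{f}_{\tau,k}=\abs{f_0}+\sup_{t\in\Omega}\int_0^t\abs{\hat f(t')}\,w_{\tau,k}(t')\,\abs{\td t'},
  \end{equation*}
  where the integral runs along the straight segment. Otherwise the norm is infinite. For a series that depends on $\tau$, we write $[f]_k=\sup_{\tau\in\Dom}\norm{f(\tau)}_{\tau,k}$.
\end{definition}

The mean value property, with the area integral written in polar coordinates around the origin, turns these norms into pointwise bounds. For example,
\begin{equation}\label{eq:pointwise}
  \abs{\hat f(t)}\leq 2Tr^{-2}e^{(K+k)T}\norm{f}_{-1,k}
\end{equation}
whenever $\Omega$ contains the disc of radius $r$ around $t$. In particular, the norms are complete. If the integral of the norms of a family of series is finite, it bounds the norm of their coefficientwise integral.

\begin{lemma}\label{lem:norms}
  The norms have the following properties.
  \begin{enumerate}
    \item They are submultiplicative.
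    \item We have $\norm{f}_{\tau,k+1}\leq\norm{f}_{\tau,k}\leq e^T\norm{f}_{\tau,k+1}$.
    \item For $\tau'\in\gamma_\tau$, we have $\norm{f}_{\tau,k}\leq\norm{f}_{\tau',k}$ and
    \begin{equation*}
      \Big\lVert\frac{g}{1-g\tau'_+}\Big\rVert_{\tau,k}\leq\frac1{K+k+\delta\abs{\tau_+}}.
    \end{equation*}
    \item For $\tau\in\Sec$ and $\sigma\geq0$, we have
    \begin{equation*}
      \norm{f}_{\tau,k}\leq e^{2T\sigma}\norm{f}_{\tau+\sigma,k}
      \quad\text{and}\quad
      \norm{f}_{\tau,k}\leq e^{(\cos\vartheta-d/2)\sigma}\norm{f}_{\tau+\sigma e^{i\vartheta},k}.
    \end{equation*}
  \end{enumerate}
\end{lemma}
\begin{proof}
  The Borel transform turns products into convolutions, and on each ray from the origin, the weight is an exponential function. This proves the first claim. The Borel transform of $g/(1-g\tau'_+)$ is $e^{\tau'_+t}$. Its modulus is at most $\exp\max\{0,\RePart(\tau_+t)\}$, which gives the displayed bound in the third claim. All other statements compare the weights pointwise. For the last one, use $\delta T=d/2$ and the inequality $\RePart(te^{i\vartheta})<\cos\vartheta-d$ on $\Omega$.
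\end{proof}

\subsection{Scale integrals}

The growth $e^{2T\sigma}$ in Lemma~\ref{lem:norms} is too fast for the first few Taylor terms, which decay only like $e^{-n\sigma}$ under dilation. This is the origin of the renormalons. We integrate these terms in the direction $e^{i\vartheta}$ instead.

\begin{lemma}\label{lem:scale}
  Let $S(\tau)$ be a series of kernels on $M_k$, whose coefficients are holomorphic for $\RePart\tau>0$ and polynomially bounded in closed subsectors. Then
  \begin{equation*}
    [\IUV S]_k\leq\frac Cd\,[S]_k .
  \end{equation*}
  If $k\geq J+2$, or if $S(\tau)$ vanishes near $p=0$ for all $\tau\in\Sec$, then
  \begin{equation*}
    [\IUV S]_k\leq\frac Ck\,[S]_k .
  \end{equation*}
  Both bounds remain true if the suprema on both sides are restricted to $\Sec$.
\end{lemma}
\begin{proof}
  Let $\tau\in\Sec$. Cauchy's theorem, applied to each coefficient, shows that
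  \begin{equation*}
    -(\IUV S)(\tau)=\int_0^\infty U_\sigma\Pi_{\geq J}S(\tau+\sigma)\,\td\sigma
    +\sum_{n=1}^{J-1}\int_0^{\infty e^{i\vartheta}}e^{-n\sigma}\,\Pi_nS(\tau+\sigma)\,\td\sigma .
  \end{equation*}
  By \eqref{eq:taylor} and Lemma~\ref{lem:norms}, the first integral has norm at most
  \begin{equation*}
    \frac{C[S]_k}{\max\{J,k-2\}-2T}\leq\frac Ck\,[S]_k .
  \end{equation*}
  In each of the other integrals, the integrand is bounded by $Ce^{-d\abs{\sigma}/2}[S]_k$. Those integrals vanish under either of the two additional hypotheses.

  For $\tau\in[-1,0]$ the norm does not depend on $\tau$, and
  \begin{equation*}
    (\IUV S)(\tau)=U_{\abs{\tau}}(\IUV S)(0)-\int_0^{\abs{\tau}}U_\sigma\Pi_{\geq1}S(\tau+\sigma)\,\td\sigma.
  \end{equation*}
  Here \eqref{eq:taylor} with $n=1$ bounds the last integral by $C[S]_k/k$.
\end{proof}

\subsection{An invariant set}

Set $K=K_0d^{-8}$. We consider the pairs $(V,\beta)$ that satisfy
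\begin{equation}\label{eq:set}
  \begin{aligned}
  [V_1]_1&\leq K^{-3/4}, & [V_2-1]_2&\leq K^{-2/3},\\
  [\beta-b]_1&\leq K^{-1/2}, &\qquad \sum_{k\geq3}R^{k-1}[V_k]_k&\leq R.
  \end{aligned}
\end{equation}

\begin{proposition}\label{prop:invariant}
  There are positive numbers $R$, $\eps_0$ and $K_0$, independent of $\vartheta$ and $d$, such that all iterates satisfy \eqref{eq:set} whenever $\abs{\eps}\leq\eps_0$.
\end{proposition}

We first show that the running coupling is small.

\begin{lemma}\label{lem:coupling}
  If $K_0$ is large and \eqref{eq:set} holds, then for all $\tau\in\Dom$ and $\tau'\in\gamma_\tau$,
  \begin{equation*}
    \norm{h(\tau')}_{\tau,k}\leq\frac2{K+k+\delta\abs{\tau_+}}.
  \end{equation*}
\end{lemma}
\begin{proof}
  Since $\alpha$ vanishes on $\Sec$, we have $[u-1]_1\leq CK^{-3/4}$. Write \eqref{eq:h} as
  \begin{equation*}
    h(\tau')=\frac{u(\tau')h_1}{1-h_1y},
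    \qquad\text{where}\quad h_1=\frac g{1-g\tau'_+}\quad\text{and}\quad y=\int_{-1}^{\tau'}u\beta-\tau'_+ .
  \end{equation*}
  On $\Sec$ we have $\RePart\tau\geq d\abs{\tau}$, so \eqref{eq:b} shows that the integral of $\abs{b-1}$ along $\gamma_{\tau'}$ is at most $C/d$. It follows that $\norm{y}_{\tau,k}\leq C/d+CK^{-1/2}\abs{\tau_+}$. By Lemma~\ref{lem:norms},
  \begin{equation*}
    \norm{h_1y}_{\tau,k}\leq\frac{C}{Kd}+\frac{C}{K^{1/2}\delta}.
  \end{equation*}
  For large $K_0$, this is at most $1/4$, and the norm of $u$ is at most $3/2$. Summing the geometric series proves the claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:invariant}]
  The initial pair satisfies \eqref{eq:set}. We assume \eqref{eq:set} for $(V,\beta)$ and verify it for $(V^*,\beta^*)$. We will have $R<1$, and $K_0$ is chosen last. So we may assume that
  \begin{equation*}
    Z=\sum_{k\geq1}R^{k-1}[V_k]_k\leq3R.
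  \end{equation*}
  The source $A_k$ vanishes near $p=0$ on $\Sec$. Hence \eqref{eq:basic} and Lemma~\ref{lem:scale} give
  \begin{equation}\label{eq:IA}
    [\IUV A_k]_k\leq C\sum_{i+j=k+1}[V_i]_i[V_j]_j,
  \end{equation}
  where the term with $\alpha$ is covered by the summand $i=1$. From \eqref{eq:basic} and Lemma~\ref{lem:coupling},
  \begin{equation*}
    [B_k]_k\leq Ck\,\frac{1+k\abs{\eps}}{K+k}\,\big([V_k]_k+[V_{k+1}]_{k+1}\big).
  \end{equation*}
  The loss of $1/d$ in Lemma~\ref{lem:scale} occurs only for $k<J+2$, where the fraction is at most $C/K$. Therefore
  \begin{equation}\label{eq:IB}
    [\IUV B_k]_k\leq C\big([V_k]_k+[V_{k+1}]_{k+1}\big)\cdot
    \begin{cases}1/(Kd)&\text{for $k<J+2$,}\\ \abs{\eps}+1/K&\text{for $k\geq J+2$.}\end{cases}
  \end{equation}

  \emph{Six or more legs.} Summing \eqref{eq:IA} and \eqref{eq:IB}, we get
  \begin{equation*}
    \sum_{k\geq3}R^{k-1}[V_k^*]_k\leq CZ^2+C\Big(\abs{\eps}+\frac1{Kd}\Big)\frac ZR
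    \leq C_1\Big(R^2+\abs{\eps}+\frac1{Kd}\Big)
  \end{equation*}
  with a constant $C_1\geq1$ that does not depend on $R$. We choose $R=1/(3C_1)$ and $\eps_0=R^2$. For large $K_0$, the sum is then at most $R$. From now on, constants may depend on $R$, so that $[V_3]_3$ and $[V_4]_4$ are at most $C$.

  \emph{Four legs.} Every term of $A_2$ contains $V_1$. So \eqref{eq:IA} and \eqref{eq:IB} show that
  \begin{equation*}
    [V_2^*-1]_2\leq CK^{-3/4}+\frac C{Kd}\leq K^{-2/3}
  \end{equation*}
  for large $K_0$. We will need a finer statement on $\Sec$. There we have
  \begin{equation*}
    A_2=V_2\sum_{i=1}^4V_1(\tau,p_i,-p_i)\,\dot G(\tau,p_i).
  \end{equation*}
  Replacing $V_2$ by $1$ changes this by at most $CK^{-3/4}K^{-2/3}\leq C/K$ in norm. Thus
  \begin{equation}\label{eq:legs}
    V_2^*=1+\sum_{i=1}^4\psi(\tau,p_i)+E
    \qquad\text{with}\qquad\norm{E(\tau)}_{\tau,2}\leq\frac C{Kd}
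  \end{equation}
  for $\tau\in\Sec$, where
  \begin{equation*}
    \psi(\tau,q)=-\int_0^\infty(V_1\dot G)(\tau+\sigma,e^{-\sigma/2}q)\,\td\sigma
  \end{equation*}
  vanishes for $\abs{q}\leq1/2$.

  \emph{The coupling.} The difference $A_3-3\cdot1\circ1$ has norm at most $CK^{-2/3}$, and it vanishes near $p=0$ on $\Sec$. By Lemma~\ref{lem:scale} and \eqref{eq:IB}, we obtain $[V_3^*-V_3^{\mathrm{tree}}]_3\leq CK^{-2/3}$. Applying $\Loop_2$ gives
  \begin{equation*}
    [\beta^*-b]_1\leq CK^{-2/3}\leq K^{-1/2}
  \end{equation*}
  for large $K_0$.

  \emph{Two legs.} The source $S=V_1\circ V_1-h\Loop_1V_2^*$ has $[S]_1\leq C/K$, so $[\IUV S]_1\leq C/(Kd)$. The same bound holds for the mass term $\Pi_{-1}\JIR S$, since the integral of $\abs{e^{\tau'-\tau}}$ along $\gamma_\tau$ is at most $C/d$.

  It remains to bound $\Pi_0\JIR S=\int_{\gamma_\tau}\Pi_0S$, which has no decaying factor. The part of the path in $[-1,0]$ contributes at most $C/K$. On $\Sec$ we have $\Pi_0(V_1\circ V_1)=0$. Furthermore, $\Loop_1$ evaluates $V_2^*$ at permutations of $(p,-p,q,-q)$. At these arguments, all terms of \eqref{eq:legs} except $E$ are independent of $p$ near $p=0$. Hence $\Pi_0S=-h\,\Pi_0\Loop_1E$ on $\Sec$, and Lemmas~\ref{lem:norms} and~\ref{lem:coupling} give
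  \begin{equation*}
    \Big\lVert\int_0^\tau\Pi_0S\Big\rVert_{\tau,1}\leq\frac{2\abs{\tau}}{K+\delta\abs{\tau}}\cdot\frac C{Kd}\leq\frac C{Kd^2}.
  \end{equation*}
  In total, $[V_1^*]_1\leq C/(Kd^2)=CK_0^{-1/4}K^{-3/4}$, which is at most $K^{-3/4}$ for large $K_0$.
\end{proof}

\subsection{The slit disc}

Theorem~\ref{thm:slit} is contained in the following statement, which also records the growth near the cut.

\begin{theorem}\label{thm:bound}
  For every $T\geq1$ there is an $\eps_0>0$ with the following property. For all $k\geq1$ and $p\in M_k$, the Borel transform of $Q_k(-1,p)$ is a holomorphic function of $t$ and $\eps$ for
  \begin{equation*}
    \abs{t}<T,\quad t\notin[1,\infty)\quad\text{and}\quad\abs{\eps}<\eps_0 .
  \end{equation*}
  For non-real $t$, its modulus is at most $\exp(C_k\abs{\ImPart t}^{-8})$, where $C_k$ does not depend on $\eps$ or $p$.
\end{theorem}
\begin{proof}
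  Apply Proposition~\ref{prop:invariant} with $T+1$ in place of $T$. At $\tau=-1$ we have $h=g$, and $\norm{g}_{-1,k}\leq1$. So for all iterates, the norm of $g^{k-1}V_k(-1)$ is at most $2R^{1-k}$. By \eqref{eq:pointwise}, their Borel transforms are locally bounded in $\Omega$, uniformly along the iteration and in $\eps$.

  Their Taylor coefficients at $t=0$ are polynomials in $\eps$, and by Lemma~\ref{lem:iteration} they become those of the Borel transform of $Q_k(-1)$. Vitali's theorem shows that this Borel transform extends to $\Omega$ with the same bounds. It is holomorphic in $\eps$ as well: after a conformal map from $\Omega$ to a disc that fixes the origin, it is a uniformly convergent Taylor series whose coefficients are polynomials in $\eps$. The extensions to different domains $\Omega$ agree, because these are convex and contain the origin.

  Now let $\abs{t}<T$ and $y=\abs{\ImPart t}>0$. Choose $\vartheta$ with the sign of $\ImPart t$ and with $\cos\vartheta=y/(4T)$, and set $d=y/(8T)$. Then
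  \begin{equation*}
    \RePart\big((1-t)e^{i\vartheta}\big)\geq y\abs{\sin\vartheta}-T\cos\vartheta\geq y/2\geq2d,
  \end{equation*}
  so $\Omega$ contains the disc of radius $d$ around $t$. The bound follows from \eqref{eq:pointwise} and $K=K_0d^{-8}$.
\end{proof}

\section{Renormalons}\label{sec:renormalons}

Fix a momentum $p\neq0$. By \eqref{eq:counting}, each coefficient in $g$ of the renormalized kernels can be expanded in $\eps$. We will see that
\begin{equation}\label{eq:expansion}
  L_1(p,-p)=\eps\Sigma+O(\eps^2)
  \quad\text{and}\quad
  \frac{L_2(p,-p,0,0)}{32\pi^2\eps}=g+\eps\Gamma+O(\eps^2)
\end{equation}
for certain series $\Sigma$ and $\Gamma$ in $g$.

\subsection{Chains of bubbles}

The calculation of $\Sigma$ and $\Gamma$ is the familiar first step of the $1/N$ expansion, compare \cite{Root,BergereDavid}. We include it for completeness.

\begin{proposition}\label{prop:chains}
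  The Borel transform $\hat\Sigma$ is holomorphic for $\abs{t}<2$, and $\hat\Gamma$ is holomorphic for $\abs{t}<1$. For real $t$ they satisfy
  \begin{equation*}
    \hat\Sigma(t)\sim-\frac{2p^4}{e^4m^2}\,\frac1{2-t}\quad\text{as $t\uparrow2$}
    \qquad\text{and}\qquad
    \hat\Gamma(t)\sim\frac{2p^2}{e^2m^2}\log(1-t)\quad\text{as $t\uparrow1$.}
  \end{equation*}
\end{proposition}
\begin{proof}
  We begin with a finite cutoff and write $G(q)=\chi(e^{-\tau_0}q^2)/(q^2+m^2)$ in this proof. By \eqref{eq:counting}, the order $\eps^0$ consists of the graphs that contract to trees. Their self-energy does not depend on the momentum, so the mass counterterm cancels it, and there is no counterterm for the field strength. The four-point kernel is then $32\pi^2\eps D(p_1+p_2)$, with the chain of bubbles
  \begin{equation*}
    D(q)=\frac g{1-gf(q)},\qquad f(q)=\int\frac{\td^4l}{\pi^2}\,G(l)\big(G(l)-G(l+q)\big).
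  \end{equation*}
  Since $D(0)=g$, this confirms the leading terms in \eqref{eq:expansion}.

  Consider a one-particle irreducible graph at order $\eps$, and follow the open index line that carries $p$. Suppose that this line does not lie on a cycle of the contracted graph. Then each of its propagators is a bridge, so it has only one vertex. The graph is thus independent of $p$, unless it is the counterterm for the field strength. By \eqref{eq:conditions}, the total effect of these graphs is to subtract a Taylor polynomial at $p=0$.

  Otherwise, the contracted graph has exactly one cycle, and all other factors are taken at order $\eps^0$. The cycle meets the open line at its first and last vertex. For the self-energy, the rest of the cycle is a chain, and we get
  \begin{equation*}
    2\int\frac{\td^4q}{\pi^2}\,D(q)\,G(q+p).
  \end{equation*}
  For the four-point kernel, there are three places for the second open line, and each gives a first order variation of this integrand:
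  \begin{itemize}
    \item It is attached by a chain $D(0)=g$ to the first open line. This varies $G(q+p)$ by $-gG(q+p)^2$.
    \item It lies on the cycle, in one of two orientations. This varies $1/D(q)$ by $2G(q)$.
    \item It is attached by a chain to a bubble on the cycle. This varies $1/D(q)$ by $-2gY(q)$, where $Y(q)=\int G(l)^2G(l+q)\,\td^4l/\pi^2$.
  \end{itemize}

  For a function $F(q)$, let $\mathcal{R}_jF$ be the mean of $F(q+p)$ over the directions of $p$, minus its Taylor terms of degree less than $2j$ in $p$. With $x=q^2$, we have shown that
  \begin{equation}\label{eq:SigmaGamma}
    \begin{aligned}
    \Sigma&=2\int_0^\infty D\,\mathcal{R}_2G\;x\,\td x,\\
    \Gamma&=-2\int_0^\infty\Big(gD\,\mathcal{R}_1(G^2)+2D^2(G-gY)\,\mathcal{R}_1G\Big)x\,\td x-2gG(p)\Sigma .
    \end{aligned}
  \end{equation}
  The last term adds the self-energies on the external legs.

  Uniformly in the cutoff, the derivatives of $G$ of order $j$ are $O(\abs{q}^{-2-j})$ for large $q$, while $f=O(\log x)$ and $Y=O(\log x/x)$. At each order in $g$, the integrands in \eqref{eq:SigmaGamma} are thus bounded by $x^{-2}$ times a power of $\log x$. By dominated convergence, \eqref{eq:SigmaGamma} also holds without cutoff. Then $G=1/(x+m^2)$ and
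  \begin{equation*}
    f=\int_0^1\log\big(1+s(1-s)x/m^2\big)\,\td s=\log(x/m^2)-2+o(1)\qquad\text{as $x\to\infty$.}
  \end{equation*}
  Pizzetti's formula expands the mean of $F(q+p)$ as $F+p^2\Delta F/8+p^4\Delta^2F/192+\cdots$. Its remainder $\mathcal{R}_jF$ equals the first omitted term, averaged over the ball of radius $\abs{p}$ around $q$ with a positive weight. Since $\Delta G=-8m^2/(x+m^2)^3$, we obtain
  \begin{equation*}
    \mathcal{R}_1G\sim-\frac{m^2p^2}{x^3},\qquad
    \mathcal{R}_2G\sim-\frac{m^2p^4}{x^4}\qquad\text{and}\qquad
    \mathcal{R}_1(G^2)\sim\frac{p^2}{x^3}.
  \end{equation*}

  The Borel transforms of $D$ and $D^2$ are $e^{tf}$ and $te^{tf}$, and a factor $g$ acts by integration in $t$. Therefore
  \begin{equation*}
    \hat\Sigma(t)=2\int_0^\infty e^{tf}\,\mathcal{R}_2G\;x\,\td x
  \end{equation*}
  converges for $\abs{t}<2$, and the asymptotics of $f$ and $\mathcal{R}_2G$ give the stated behaviour at $t=2$. All terms of $\hat\Gamma$ except the first are holomorphic for $\abs{t}<2$ as well. The derivative of the first term is
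  \begin{equation*}
    -2\int_0^\infty e^{tf}\,\mathcal{R}_1(G^2)\;x\,\td x\sim-\frac{2p^2}{e^2m^2}\,\frac1{1-t}\qquad\text{as $t\uparrow1$.}\qedhere
  \end{equation*}
\end{proof}

\subsection{Persistence}

A limit of holomorphic functions can acquire a singularity, so Proposition~\ref{prop:chains} alone says nothing about finite $N$. To exclude this, we use Levinson's log-log theorem \cite{Levinson}, see also \cite[Section~VII.D.7]{Koosis}.

\begin{theorem}[Levinson]\label{thm:levinson}
  Let $W\subset\C$ be open, and let $\mathcal{M}\colon(0,\infty)\to[e,\infty)$ be decreasing with $\int_0^1\log\log\mathcal{M}(y)\,\td y<\infty$. Then the holomorphic functions $F$ on $W$ that satisfy $\abs{F(t)}\leq\mathcal{M}(\abs{\ImPart t})$ for all non-real $t$ form a locally bounded family.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
  Take $T=4$ in Theorem~\ref{thm:bound}, and let $N$ be so large that $\eps<\eps_0$. Denote by $F_\eps$ the Borel transform of
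  \begin{equation*}
    \frac1\eps\Big(\frac{L_2(p,-p,0,0)}{32\pi^2\eps}-g\Big).
  \end{equation*}
  It has the same singularities as the Borel transform of $S_4(p)$. By \eqref{eq:expansion}, the bracket vanishes at $\eps=0$. So Theorem~\ref{thm:bound} and the Schwarz lemma in the variable $\eps$ show that
  \begin{equation}\label{eq:final}
    \abs{F_\eps(t)}\leq\exp\big(C\abs{\ImPart t}^{-8}\big)
  \end{equation}
  for all non-real $\abs{t}<4$, with a constant that does not depend on $N$. Since $F_\eps$ is holomorphic in the slit disc, its radius of convergence is $t_N\geq1$. If $t_N<4$, then $t=t_N$ is the only possible singular point on the circle of convergence, and hence it is singular.

  Suppose that $t_N\geq1+\eta$ for infinitely many $N$. The corresponding functions $F_\eps$ are holomorphic in the disc $W=\{\abs{t}<1+\eta\}$. The majorant in \eqref{eq:final} has $\log\log\mathcal{M}(y)=O(\log(1/y))$ near zero, which is integrable. By Theorem~\ref{thm:levinson} and Montel's theorem, a subsequence converges to a holomorphic function on $W$.

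  The Taylor coefficients of $F_\eps$ are polynomials in $\eps$, and they tend to those of $\hat\Gamma$. Hence $\hat\Gamma$ extends holomorphically to $W$. This contradicts Proposition~\ref{prop:chains}, according to which $\hat\Gamma$ is unbounded near $t=1$. We conclude that $t_N<1+\eta$ for all large $N$.

  For $S_2(p)$, apply the same argument to $L_1(p,-p)/\eps$ in the disc $\abs{t}<2+\eta$. The limit would be a holomorphic extension of $\hat\Sigma$, which is unbounded near $t=2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
  The coefficients satisfy $\limsup_n(\abs{f_n}/n!)^{1/n}=1/t_N>0$, and the Borel transform cannot be continued along the positive axis through $t_N$.
\end{proof}

\begin{remark}
  A redefinition of the coupling cannot repair this. The series $g+O(g^2)$ that are Borel summable in a sector around the positive axis form a group under composition \cite[Chapter~5]{Sauzin}. Up to normalization, $g$ is the four-point function at zero momentum. So there is no coupling $\tilde g=g+O(g^2)$ in which $S_4(0)$ and $S_4(p)$ are both summable in this sense.
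\end{remark}

\section{Outlook}

We have shown that the renormalon of the bubble chains survives the sum over all graphs, when $N$ is large. Several questions remain open.
\begin{enumerate}
  \item Is $t_N$ exactly $1$ for the four-point function? This would follow if the Borel transform could be continued from above across the interval $(1,2)$. Our domains $\Omega$ are convex and only approach this interval.
  \item What is the nature of the singularity? Its exponents are predicted to be determined by the anomalous dimensions of the operators of dimension six \cite{Parisi,BergereDavid}. Our argument avoids these exponents altogether.
  \item How small can $N_0$ be made? For Theorem~\ref{thm:slit} in a disc slightly larger than the unit disc, the Lipatov bound of \cite{MNRS} suggests that no condition on $N$ is needed. To exclude a cancellation at $N=1$, however, seems to require a new idea.
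  \item Can that cancellation be excluded first in tropical field theory? There the kernels are numbers, all coefficients are rational, and hundreds of them are known \cite{BP}.
\end{enumerate}

\end{document}
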